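\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{example}[Thm]{Example}
\newtheorem{remark}[Thm]{Remark}
\def\proof{\medskip\noindent{\it Proof --- \ }}
\def\cqfd{\hfill$\Box$\bigskip}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\g{\mathfrak g}
\def\CC{\mathcal C}\def\D{\mathcal D}\def\G{\mathcal G}\def\H{\mathcal H}
\def\L{\mathcal L}\def\F{\mathcal F}\def\M{\mathcal M}\def\P{\mathcal P}
\def\U{\mathcal U}\def\V{\mathcal V}\def\Y{\mathcal Y}\def\A{\mathcal A}
\def\X{\mathfrak X}\def\QV{\mathfrak M^\bullet}\def\r{\mathfrak r}\def\j{\mathfrak j}
\def\E{\mathbb E}\def\B{\mathbb B}\def\hA{\widehat A}\def\wh{\widehat}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Mod}{Mod}
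\DeclareMathOperator{\rep}{rep}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{\bf Quantum loop algebras and moduli of complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Q$ be a Dynkin quiver and let $U_q(L\g)$ be the quantum loop algebra of the same type. Hernandez and Leclerc identified the quantum Grothendieck ring of a tensor category $\CC_\Z$ of finite-dimensional $U_q(L\g)$-modules with the derived Hall algebra of $Q$. We construct the tensor category $\CC_\Z$ itself from the derived category of $Q$.

Let $\M$ be the To\"en--Vaqui\'e moduli stack of objects of $D^b(\mathrm{mod}\,\C Q)$. We prove that $\CC_\Z$ is equivalent to the category of finite-dimensional nilpotent modules over the extension algebra of the intersection cohomology complexes of $\M$. Under this equivalence, the tensor product of $U_q(L\g)$-modules is induced by the Hall correspondence of exact triangles.

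For the proof, we show that both categories are the same localization of a tensor category attached to the module varieties of the repetitive algebra of $Q$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

{\bf 1.1}\quad Fix a simply-laced complex simple Lie algebra $\g$ and a number $q\in\C^*$ of infinite order. Put $U=U_q(L\g)$. We keep the notation of \cite{HL}. Thus $\CC_\Z$ is the tensor category of finite-dimensional $U$-modules of type 1 whose composition factors $L(m)$ are labelled by dominant monomials in the variables $Y_{i,p}$, $(i,p)\in\wh I$, and $M(m)$ is the standard module with head $L(m)$.

Nakajima \cite{N1,N3} and Varagnolo--Vasserot \cite{VV} used quiver varieties to compute the simple characters and to deform the Grothendieck ring of $\CC_\Z$. Let $Q$ be an orientation of the Dynkin diagram, $A=\C Q$, and $\D=D^b(\mathrm{mod}\,A)$. Hernandez and Leclerc \cite{HL} discovered that the deformed ring specializes to To\"en's derived Hall algebra \cite{T} of $Q$. Their proof compares two presentations, and it gives no information on morphisms or extensions between modules. It leaves open whether the \emph{category} $\CC_\Z$, with its tensor product, can be built from $\D$. We show that it can.

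\bigskip\noindent
{\bf 1.2}\quad Let $\M$ be the moduli stack of objects of $\D$ \cite{TV}. Its points are the isomorphism classes of objects $X$. Each of them has an intersection cohomology complex $IC_X$, and corresponds to a dominant monomial $m_X$.

For an open substack $\U$ with finitely many points, let $\P(\U)$ be the category of finite sums of even shifts of the $IC_X|_\U$, with morphism spaces $\Ext^*$. Consider the contravariant linear functors from $\P(\U)$ to finite-dimensional vector spaces which vanish in large degrees. As $\U$ grows, they form an abelian category $\H$. It has one simple object $L_X$ for every $X$, and it contains the dual stalk functors $M_X(F)=H^*(F_X)^*$.

The stack $\M_2$ of exact triangles gives the Hall correspondence
\[
\M\times\M\xleftarrow{\ \kappa\ }\M_2\xrightarrow{\ p\ }\M .
\]
We put $\Res=\kappa_!p^*$, and we define a product on $\H$ by
\begin{equation}\label{product}
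(M\otimes N)(F)=(M\boxtimes N)(\Res F).
\end{equation}

\begin{Thm}\label{main}
There is an equivalence of $\C$-linear tensor categories
\[
\H\overset{\sim}{\longrightarrow}\CC_\Z .
\]
It sends $L_X$ to the simple module $L(m_X)$, and $M_X$ to the standard module $M(m_X)$.
\end{Thm}

Formula (\ref{product}) is the derived Hall product, with sums over finite sets replaced by cohomology with compact supports (Remark~\ref{hall}). So Theorem~\ref{main} is a categorical form of the theorem of \cite{HL}.

\bigskip\noindent
{\bf 1.3}\quad The category $\H$ is defined without reference to $U$ or to $q$, and it comes from a graded category. Hence:

\begin{Cor}\label{cor}
\begin{itemize}
\item[(a)] The modules with composition factors among the $L(m_X)$, $X\in\U$, form a category equivalent to that of finite-dimensional nilpotent modules over
$\bigoplus_{X,Y\in\U}\Ext^*_\U(IC_X,IC_Y)^{\rm op}$.
\item[(b)] The tensor category $\CC_\Z$ is independent of $q$. It has a graded version, which is again a tensor category, and to which all simple and standard modules lift.
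\item[(c)] The tensor category $\H$ is rigid.
\end{itemize}
\end{Cor}

\bigskip\noindent
{\bf 1.4}\quad The closest earlier results concern the subcategory $\CC_Q$ of \cite{HL}, or type $A$. Fujita \cite{F1,F2} proved that the blocks of $\CC_Q$ are module categories over quiver Hecke algebras, that is, over extension algebras on the representation spaces of $Q$. In type $A$, the geometric approach goes back to Ginzburg and Vasserot \cite{GV}. Kang, Kashiwara and Kim \cite{KKK} compared $\CC_\Z$ in type $A$ with a localization of a quotient of the category of quiver Hecke modules of type $A_\infty$; see also \cite{F3}. That the underlying abelian category does not depend on $q$ follows from the work of Gautam and Toledano Laredo \cite{GTL}.

For the whole of $\CC_\Z$ in all types $A,D,E$, the known relations with $\D$ concern strata and Grothendieck rings: see Leclerc--Plamondon \cite{LP}, Keller--Scherotzke \cite{KS} and Scherotzke--Sibilla \cite{SS}. A sheaf-theoretic derived Hall algebra on $\M$ was proposed by To\"en \cite{T} and developed by Yanagida \cite{Y}, without quantum loop algebras.

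\bigskip\noindent
{\bf 1.5}\quad Nakajima's convolution algebras are too large to describe $\CC_\Z$. For instance, they give self-extensions to the trivial module (Example~\ref{ex}). We locate the excess as follows. By \cite{LP}, certain graded quiver varieties are module varieties of the repetitive algebra $\hA$. We show that these are smooth charts of $\M$, and that the excess is the cohomology of the automorphism groups of the projective summands. Dividing by suitable tautological classes, we obtain a tensor category $\G$ with tensor functors
\[
\H\xleftarrow{\ \Psi\ }\G\xrightarrow{\ \Phi\ }\CC_\Z .
\]
We prove that each functor is the localization at the objects attached to the projective $\hA$-modules. This idea is borrowed from \cite{KKK} and from Gorsky's semi-derived Hall algebras \cite{Go}.

The results are limited to simply-laced $\g$ and to $q$ of infinite order. We do not prove that the equivalence commutes with shifts of the spectral parameter.

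\bigskip\noindent
{\bf 1.6}\quad Section~\ref{s2} collects elementary facts on even complexes. Section~\ref{s3} constructs $\G$ and studies $\Psi$. In Section~\ref{s4} we study $\Phi$ as a functor of abelian categories, and in Section~\ref{s5} we show that it respects tensor products. Theorem~\ref{main} is proved in Section~\ref{s6}.

\section{Even complexes}\label{s2}

\subsection{Background}

Our stacks are derived higher Artin stacks, locally of finite presentation over $\C$. Sheaves have complex coefficients and are taken in the analytic topology. They depend only on the reduced truncation of the stack. We use the six operations as in \cite{Kh} (see \cite{LZ} for the \'etale version), including the following form of homotopy invariance.

\begin{itemize}
\item[(H)] Let $g$ be a torsor under the total space of a perfect complex of amplitude $\le0$ and rank $r$. Then $g$ is smooth and surjective, and the trace $g_!g^*\to[-2r]$ is an isomorphism.
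\end{itemize}
Traces are compatible with composition and base change.

We normalize $IC_y$ so that it restricts to the constant sheaf in degree $0$ on $y$. A bounded constructible complex is \emph{even} if its stalks and costalks vanish in odd degrees. We call a stack $\Y$ \emph{admissible} if:
\begin{itemize}
\item it has finitely many points, and every $IC_y$ is even;
\item each point $y$ is a locally closed substack, classifying an extension of a product $G_y$ of general linear groups by a group stack with unipotent homotopy groups.
\end{itemize}
The cohomology of $y$ is then $H_y:=H^*(BG_y)$, and an even complex on $y$ is a sum of even shifts of the constant sheaf. Let $\P(\Y)$ be the category of even complexes, with morphism spaces $\Ext=\bigoplus_n\Ext^n$. In this category $F$ and $F[2]$ are canonically isomorphic, so we ignore even shifts. We write $H(F)$ for total cohomology.

The next lemma is standard (compare \cite{JMW,Ka}).

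\begin{Lem}\label{layers}
Let $i\colon y\to\Y$ be a closed point, with complement $\Y'$. For $F,F'\in\P(\Y)$ there are exact sequences of groups concentrated in even degrees
\begin{gather*}
0\to\Hom_{H_y}(H(i^*F),H(i^!F'))\to\Ext_\Y(F,F')\to\Ext_{\Y'}(F,F')\to0,\\
0\to H(i^!F)\to H(\Y,F)\to H(\Y',F)\to0.
\end{gather*}
The first term of the first sequence is spanned by the morphisms factoring through $IC_y$. Every object of $\P(\Y)$ is a sum of objects $IC_z$.
\end{Lem}

\proof
The complexes $i^*F$ and $i^!F'$ are sums of even shifts of the constant sheaf, so the left-hand terms are even. The right-hand terms are even by induction on the number of points. Hence the long exact sequences break up, and the claim about factorization is clear.

Let $z$ be open in the support of $F$. Near $z$, the complex $F$ has a summand $IC_z$. The inclusion and the projection lift to $\Y$, and their composite is a nonzero scalar. So $IC_z$ splits off, and we conclude by induction.
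\cqfd

Removing closed points one at a time, we get a filtration of $\Ext(F,F')$ whose subquotients we call \emph{layers}. Comparing layers gives the K\"unneth formula for $\P(\Y_1\times\Y_2)$.

\subsection{Modules}

Give $\Ext^n(IC_y,IC_z)$ the \emph{degree} $n+\dim y-\dim z$. This is the usual degree between the perverse shifts. It is nonnegative, and the morphisms of degree $0$ are the scalars. After decomposing $F$, we obtain a grading of $\Ext(F,F)$. A hat denotes completion with respect to the grading.

Let $\Mod(\Y)$ be the category of contravariant linear functors from $\P(\Y)$ to finite-dimensional vector spaces which vanish on morphisms of large degree. If $F$ contains every $IC_y$, evaluation at $F$ identifies $\Mod(\Y)$ with the category of finite-dimensional $\Ext(F,F)^{\rm op}$-modules killed in large degrees. We denote the simple objects by $L_y$, and we put $M_y(F)=H^*(F_y)^*$.

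By Lemma~\ref{layers}, if $\Y'$ is open in $\Y$ then $\Mod(\Y')$ is the Serre subcategory of $\Mod(\Y)$ generated by the $L_y$, $y\in\Y'$.

\section{Moduli of complexes and repetitive algebras}\label{s3}

\subsection{Charts}\label{charts}

The repetitive algebra $\hA$ is self-injective, and its stable category is $\D$ \cite{Ha}. We write $\underline N\in\D$ for the image of a module $N$. The Auslander--Reiten quiver of $\hA$ is connected and has no oriented cycles. In particular the indecomposable modules have no self-extensions, and they are determined by their dimension vectors.

The set of vertices of $\hA$ is $\Sigma=I\times\Z$, and we call the second coordinate the \emph{level}. Each indecomposable projective $P_\sigma$ lives in two consecutive levels. There it restricts to an indecomposable projective and an indecomposable injective $A$-module. Put $\Lambda=\Z^{(\Sigma)}$. Let $\Lambda_h$ be the sublattice supported in the levels $-h,\dots,h$, and let $\Sigma_h=\{\sigma\mid\underline\dim\,P_\sigma\in\Lambda_h\}$. The projective $A$-modules give a basis of $\Z^I$, and so do the injective ones. Therefore
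\begin{equation}\label{basis}
\Lambda_h=\Lambda_0\oplus\bigoplus_{\sigma\in\Sigma_h}\Z\,\underline\dim\,P_\sigma .
\end{equation}
The natural map $\Lambda\to K_0(\D)$, $d\mapsto[d]$, is bijective on $\Lambda_0$.

For a dimension vector $d$, let $\X_d$ be the derived moduli stack of $\hA$-modules of dimension $d$. It is open in the moduli of objects of the derived category of a finite convex part of $\hA$. Its truncation is $[\rep_d/G_d]$, where $\rep_d$ is the module variety and $G_d=\prod_\sigma GL(d_\sigma)$.

The functor $N\mapsto\underline N$ is the quotient of $D^b(\mathrm{mod}\,\hA)$ by the perfect complexes. So it has a dg lift, and it induces a morphism $f=f_d\colon\X_d\to\M$.

\begin{Prop}\label{smooth}
The morphism $f_d$ is smooth of constant relative dimension, and injective on points.
\end{Prop}

\proof
For modules $N,N'$, let $K(N,N')$ be the fibre of
\[
\RHom_{\hA}(N,N')\to\RHom_A(\underline N,\underline{N}').
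\]
This map is bijective on $H^k$ for $k\ge1$ and surjective on $H^0$. Hence
\begin{equation}\label{K}
H^k(K(N,N'))=0\qquad(k\ge1).
\end{equation}
The tangent complex of a moduli of objects at $N$ is $\RHom(N,N)[1]$ \cite[\S3]{TV}. So the relative tangent complex $K(N,N)[1]$ has amplitude $\le-1$, and $f$ is smooth. Its relative dimension depends only on $d$.

Two stably isomorphic modules differ by projective summands. If they have the same dimension vector, they are isomorphic by (\ref{basis}).
\cqfd

Thus the image $\U_d$ of $f_d$ is open and has finitely many points. By (\ref{basis}), any finite set of objects with the same class in $K_0(\D)$ lies in some $\U_d$. If $x\in\X_d$ lies over $X$ and contains $P_\sigma$ exactly $p_\sigma$ times, then
\begin{equation}\label{stab}
G_x=G_X\times\prod_\sigma GL(p_\sigma).
\end{equation}
Here $G_X$ is the product of the general linear groups of the multiplicity spaces of $X$.

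\subsection{Quiver varieties}\label{qv}

We use the notation $\QV_0(W)$ and $Y^WA^V$ of \cite[\S9.2]{HL}.

\begin{Thm}[{\cite[\S2--4]{LP}}]
There is an injection $\Sigma\to\wh I$, attaching to $d$ a graded space $W=W^d$, and a $G_d$-equivariant isomorphism $\QV_0(W)\cong\rep_d$ which identifies strata with orbits. The dominant monomial $Y^WA^V$ of the stratum of a module $N$ depends only on $X=\underline N$. Call it $m_X$. The map $X\mapsto m_X$ is a bijection onto the dominant monomials, and $m_{X\oplus X'}=m_Xm_{X'}$.
\end{Thm}

We also write $m_x$ for the monomial of an orbit $x$. Let
\[
\pi\colon\QV_d=\bigsqcup_V\QV(V,W)\to\rep_d
\]
be Nakajima's projective morphism from the smooth graded quiver variety. Put $\L_d=\pi_*\C=\bigoplus_V\L_V$. We need the following facts.

\begin{itemize}
\item[(G1)] If $x$ lies in the support of $\L_V$, then $m_x\ge Y^WA^V$. If $m_x=Y^WA^V$, then $\QV(V,W)\to\rep_d$ is an isomorphism over $x$. In particular $x\subset\overline y$ implies $m_x\ge m_y$ \cite[\S3, \S4]{N1}.
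\item[(G2)] The fibre of $\pi$ over $x$ is the central fibre of the graded quiver variety of $m_x$. It has no odd cohomology \cite[\S3.3, \S7]{N1}.
\item[(G3)] The restriction $H^*_{G_d}(\QV_d)\to H^*(\pi^{-1}(x))$ is surjective.
\end{itemize}

Fact (G3) follows from the theorem of McGerty and Nevins \cite{MN} that tautological classes generate the cohomology of quiver varieties. By equivariant formality and localization, the same holds for the torus fixed loci $\QV(V,W)$, hence for their central fibres, which are deformation retracts. Under (G2), the tautological bundles of $\QV_d$ restrict to those of the central fibre, up to trivial bundles.

By the decomposition theorem, (G1) and (G2), the complex $\L_d$ is a sum of even shifts of the $IC_x$, every $IC_x$ occurs, and all of them are even. So $\X_d$ is admissible. Since $f$ is smooth, $f^*IC_X=IC_x$, and $\U_d$ is admissible too. We define $\H$ as the union of the categories $\Mod(\U)$, for $\U$ open with finitely many points. It is the direct sum of subcategories $\H_\alpha$, $\alpha\in K_0(\D)$.

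Let now $\Y$ be a finite product of stacks $\X_d$, and $\F$ the external product of the $\L_d$. For $\V\subset\Y$ open, put $\nabla_\V=H(\V,\F)$. For a closed point $i\colon z\to\V$, put
\[
D_z=H(i^!\F)\subset\nabla_\V,\qquad T_z=H(i^*\F),
\]
and let $r\colon\nabla_\V\to T_z$ be the restriction. The varieties $\rep_d$ contract to the semisimple module $0$. Hence $\nabla:=\nabla_\Y$ equals $T_0$, and it is free over $H_0$.

\begin{Lem}\label{faithful}
\begin{itemize}
\item[(a)] The image of $r$ generates the $H_z$-module $T_z$.
\item[(b)] The map $r$ is injective on $D_z$.
\item[(c)] The algebra $\Ext_\V(\F,\F)$ acts faithfully on $\nabla_\V$.
\end{itemize}
\end{Lem}

\proof
Part (a) follows from (G3) and Nakayama's lemma.

Let $T$ be a maximal torus of $G_z$. The tangent space of a $T$-stable slice at $z$ embeds in $\Ext^1(z,z)$. This space has no nonzero fixed vector, because the indecomposable modules have no self-extensions. So $z$ is an isolated fixed point of the slice, and $D_z\to T_z$ is generically bijective by the localization theorem. Since $D_z$ is free over $H_z$, we get (b).

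By induction, an element acting by zero lies in the layer $\Hom_{H_z}(T_z,D_z)$. It kills the image of $r$, so it is zero by (a).
\cqfd

\subsection{Restriction functors}

Short exact sequences of $\hA$-modules give correspondences
\[
\X_{d'}\times\X_{d''}\leftarrow\X_{d',d''}\to\X_d\qquad(d=d'+d''),
\]
and functors which we again denote by $\Res$. Let $\lambda\colon\C^*\to G_d$ be the cocharacter which scales one of the two summands of $W^d=W^{d'}\oplus W^{d''}$. Then $\Res$ is restriction to the attracting set of $\lambda$, followed by direct image with compact supports to the fixed locus $\rep_{d'}\times\rep_{d''}$. We order the two factors, here and on $\M$, so as to agree with the coproduct used in \cite{N2}.

The attracting set in $\QV_d$ is filtered by vector bundles over the components of $\QV_{d'}\times\QV_{d''}$. Extensions between even complexes split. We thus get the formula of \cite[\S4]{VV}:
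\begin{equation}\label{ResL}
\Res\L_V\cong\bigoplus_{V'\oplus V''=V}\L_{V'}\boxtimes\L_{V''}.
\end{equation}
In particular $\Res$ preserves even complexes. By base change, both ways of iterating $\Res$ give the functor $\Res_3$ defined by three-step filtrations, and four-step filtrations give the pentagon identity. So (\ref{product}) makes $\bigoplus_d\Mod(\X_d)$ a tensor category.

\begin{Prop}\label{Psi}
Up to an even shift, $\Res\circ f^*\cong(f\times f)^*\circ\Res$, compatibly with associativity. Hence (\ref{product}) makes $\H$ a tensor category, and $\Psi(M)=M\circ f^*$ is a tensor functor.
\end{Prop}

\proof
Consider the natural map
\[
g\colon\X_{d',d''}\to\M_2\times_{\M\times\M}(\X_{d'}\times\X_{d''}).
\]
Let $N$ and $N'$ be the universal quotient and submodule. Over $\X_{d'}\times\X_{d''}$, the source and the target of $g$ are the total spaces of $\RHom_{\hA}(N,N')[1]$ and $\RHom_A(\underline N,\underline{N}')[1]$. By (\ref{K}), $g$ is a torsor under the total space of $K(N,N')[1]$, and (H) applies. Its trace, together with base change, gives the isomorphism.

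The analogue of $g$ for three-step filtrations is, in two ways, a composite of base changes of such maps. Compatibility with associativity therefore follows from the compatibility of traces with composition.

Since $g$ is surjective, $p(\kappa^{-1}(\U_{d'}\times\U_{d''}))\subset\U_d$. Evenness can be tested on the charts. So $\Res$ maps $\P(\U_d)$ to $\P(\U_{d'}\times\U_{d''})$, and (\ref{product}) is defined on $\H$. The unit is $L_0=M_0$, since the zero object is an open point without automorphisms.
\cqfd

\subsection{The tensor category $\G$}

Let $\ell_\sigma\colon\Lambda\to\Z$ be the coordinate along $\underline\dim\,P_\sigma$ in (\ref{basis}). Apply it to the family of tautological bundles $(W_\tau)_{\tau\in\Sigma}$ on $BG_d$. This gives a virtual bundle $\mathcal T_\sigma$. For $d\in\Lambda_h$, it vanishes unless $\sigma\in\Sigma_h$.

Let $R$ be the polynomial ring in variables $t_{\sigma,k}$ $(\sigma\in\Sigma_h,\ k\ge1)$ of degree $2k$. Map it to $H^*(BG_d)$ by $t_{\sigma,k}\mapsto\ch_k(\mathcal T_\sigma)$, and let $\r$ be the ideal generated by the variables.

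Let $\G_d\subset\Mod(\X_d)$ be the full subcategory of modules killed by $\r$. The classes $\ch_k(\mathcal T_\sigma)$ are additive for $d=d'+d''$. Hence $\G=\bigoplus_d\G_d$ is a tensor subcategory. It contains all $L_x$ and $M_x$, and we have $\Psi(L_x)=L_X$ and $\Psi(M_x)=M_X$. We put
\[
C_\sigma:=L_{P_\sigma}\in\G_{\underline\dim\,P_\sigma}.
\]
Thus $\Psi(C_\sigma)$ is the unit object.

Let $\U\subset\U_d$ be open, with $d\in\Lambda_h$. Say that $d$ is \emph{$n$-deep} for $\U$ if $p_\sigma\ge n$ in (\ref{stab}) for all $X\in\U$ and all $\sigma\in\Sigma_h$. Such vectors exist for every $n$: it suffices to add to $d$ enough dimension vectors of projectives.

\begin{Prop}\label{stable}
For $F\in\P(\U)$, the homomorphism
\[
\Ext_\U(F,F)\otimes R\to\Ext_{f^{-1}\U}(f^*F,f^*F)
\]
is surjective. If $d$ is $n$-deep, it is bijective in degrees $\le2n$. The same holds for the map induced on each layer.
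\end{Prop}

\proof
The functor $f^*$ commutes with stalks and costalks. So on the layer of $X$, our map is the tensor product of $H_X\otimes R\to H_x$ with the identity of a vector space in degrees $\ge0$.

By the definition of $\ell_\sigma$, the restriction of $\mathcal T_\sigma$ to $G_x$ is the sum of the vector representation of $GL(p_\sigma)$ and a virtual representation of $G_X$. The classes $\ch_1,\dots,\ch_p$ of the vector representation freely generate $H^*(BGL(p))$. Hence $H_X\otimes R\to H_x$ is surjective, and it is bijective in degrees $\le2n$ when all $p_\sigma\ge n$.
\cqfd

\begin{Cor}\label{PsiLoc}
The functor $\Psi$ is fully faithful on each $\G_d$. Every object of $\H_\alpha$ comes from some $\G_d$ with $[d]=\alpha$.
\end{Cor}

\proof
The first claim follows from surjectivity. An object of $\Mod(\U)$ killed in degrees $>2n$ comes from $\G_d$ whenever $d$ is $n$-deep for $\U$.
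\cqfd

\section{Quantum loop algebras}\label{s4}

\subsection{Background}\label{R}

Put $\E_d=\Ext(\L_d,\L_d)^{\rm op}$. This is the equivariant Borel--Moore homology of $\QV_d\times_{\rep_d}\QV_d$, with the convolution product. It is a finite module over $H^*(BG_d)$.

Nakajima \cite[\S9, \S12]{N1} constructed a homomorphism from $U$ to an equivariant $K$-group. Composing it with localization and the Riemann--Roch map as in \cite[\S3]{F2}, we obtain
\[
\phi\colon U\to\wh\E_d .
\]
Nakajima works modulo torsion. This is harmless here: torsion classes act by zero on the free module $K(\pi^{-1}(0))$, so they map to zero by Lemma~\ref{faithful}~(c). We set $\Phi(M)=M(\L_d)$, and we recall three facts.

\begin{itemize}
\item[(R1)] The summand $M(\L_V)$ is the generalized $\ell$-weight space of $Y^WA^V$. On it, the Drinfeld--Cartan series act by a multiplicative characteristic class of the virtual bundles
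\[
C_{i,p}=W_i(p)-V_i(p+1)-V_i(p-1)+\sum_{j\sim i}V_j(p).
\]
A Chern root $c$ of $C_{i,p}$ contributes the eigenvalue of $Y_{i,p}$, with the spectral parameter multiplied by $e^c$. The generators $x^\pm_{i,r}$ act by the Hecke correspondences and their transposes, multiplied by invertible tautological classes \cite[\S9, \S13]{N1}.
\item[(R2)] We have $\Phi(L_x)=L(m_x)$ and $\Phi(M_x)=M(m_x)$. The latter module is generated by its highest $\ell$-weight vector \cite[\S13.3, \S14.3]{N1}.
\item[(R3)] Let $v$ be a vector of weight $\sum n_i\varpi_i$ in a finite-dimensional module, killed by all $x^+_{i,r}$. The Drinfeld--Cartan subalgebra acts on $v$ through the representation ring of $\prod GL(n_i)$ \cite{CP}. If $v$ is an eigenvector of $\ell$-weight $m$, then $Uv$ is a quotient of $M(m)$ \cite{N4,BN,N6}.
\end{itemize}

The anti-involution of $U$ which exchanges $x^+_{i,r}$ and $x^-_{i,r}$ gives a version of (R3) for right modules. It also gives a duality fixing the simple modules.

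A nonsplit extension of two distinct simple modules, or else its dual, is generated by a highest $\ell$-weight vector. By (R2) and (R3), both factors then come from the same $\U_d$. We recover the known decomposition $\CC_\Z=\bigoplus_\alpha\CC_\alpha$, where the simple objects of $\CC_\alpha$ are the $L(m_X)$ with $X$ of class $\alpha\in K_0(\D)$.

\subsection{Truncations}

Let $\U$ be an open subset of some $\U_d$. Let $B$ be the inverse limit of the images of $U$ in $\End(Z)$, where $Z$ runs over the modules with composition factors $L(m_X)$, $X\in\U$. Let $\j$ be the radical of $B$. Powers of $\j$ are understood to be closed.

Let $\E$ be the quotient of $\E_d$ given by restriction to $f^{-1}\U$. By (R2), $\phi$ extends to a continuous homomorphism $B\to\wh\E$, which maps $\j$ into positive degrees.

Choose $X\in\U$ such that the weight of $m=m_X$ has maximal height. By (G1), $X$ is closed in $\U$. Let $B'$ and $\E'$ be the algebras attached to $\U\setminus\{X\}$, and put $w=\dim M(m)$. The following description of the kernel adapts the method of \cite{F1}.

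\begin{Lem}\label{cell}
There are an idempotent $e\in B$, a surjection $\wh H_X\to eBe$, and elements $u_a\in Be$, $v_b\in eB$ $(1\le a,b\le w)$, with the following properties.
\begin{itemize}
\item[(a)] The kernel of $B\to B'$ is $\sum_{a,b}u_a\wh H_Xv_b$.
\item[(b)] For every $d$ with $\U\subset\U_d$, the kernel $\mathbb L$ of $\wh\E\to\wh\E'$ is a free $\wh H_x$-module with basis $\phi(u_av_b)$. Moreover $\phi(u_a\xi v_b)=\xi\,\phi(u_av_b)$ for $\xi\in\wh H_X\subset\wh H_x$.
\end{itemize}
\end{Lem}

\proof
Let $e$ be the projector onto the generalized $\ell$-weight space of $m$. It kills every simple $B$-module other than $L(m)$. So the kernel of $B\to B'$ is the closure of $BeB$.

By maximality, all $x^+_{i,r}$ kill $e$. By the triangular decomposition, $eBe$ is topologically generated by the Drinfeld--Cartan subalgebra. By (R3), it is a quotient of the completion at $m$ of the representation ring. The Chern character identifies this completion with $\wh H_X$. Again by (R3) and by Nakayama's lemma, each of $Be$ and $eB$ has $w$ generators over $\wh H_X$. This proves (a).

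Write $m=Y^WA^V$. Then $\phi(e)$ is the projector onto $\L_V$. By (G1), the restriction of $\L_V$ to $f^{-1}\U$ is the constant sheaf on $x$. By Lemma~\ref{layers} and (G2), we have $e\wh\E e=\wh H_x$, the modules $\wh\E e$ and $e\wh\E$ are free of rank $w$ over this ring, and
\[
\mathbb L=\wh\E e\otimes_{\wh H_x}e\wh\E .
\]

The point of $\QV(V,W)$ above a module is the direct sum of the corresponding points above its indecomposable summands. Hence the virtual $G_x$-module $C_{i,p}$ is the multiplicity space of the summand with monomial $Y_{i,p}$. By (R1), the map $\wh H_X\to e\wh\E e$ is therefore the inclusion given by (\ref{stab}).

Modulo the maximal ideal of $\wh H_x$, the left module $\wh\E e$ is $M(m)$, which is generated by $e$. So the $\phi(u_a)$ form a basis of $\wh\E e$.

It remains to treat $e\wh\E$. Let $\E^\circ$ be the closed subalgebra of $\wh\E$ generated by $\phi(U)$ and $H^*(BG_d)$. By (R1), it contains the projectors onto the $\L_{V'}$ and the Chern classes of the $C_{i,p}$. By induction on $p$, it contains the Chern classes of the $V_i(p)$. So $\E^\circ$ is topologically generated by these projectors, the tautological classes, the Hecke correspondences and their transposes. It is therefore stable under the transposition of correspondences, which exchanges $\wh\E e$ and $e\wh\E$. Hence $e\wh\E$ is also generated by $e$ modulo the maximal ideal, and the $\phi(v_b)$ form a basis.
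\cqfd

\begin{Prop}\label{onto}
We have $\wh\E_d=\phi(U)\,\wh H^*(BG_d)$. Moreover $U$ maps onto the quotient of $\E_d$ by $\r$ and by the elements of degree $>n$, for every $n$.
\end{Prop}

\proof
We saw that $H_X\otimes R\to H_x$ is surjective. By Lemma~\ref{cell} and induction on the number of points, $\phi(U)R$ is dense in $\wh\E_d$. This gives the second claim. It gives the first one because submodules of a finite $\wh H^*(BG_d)$-module are closed.
\cqfd

\begin{Prop}\label{kernel}
For every $k$ there is $n$ with the following property. If $d$ is $n$-deep for $\U$, then the kernel of $B\to\E/(\r\E+\E_{>2n})$ is contained in $\j^k$.
\end{Prop}

\proof
We use induction on the number of points of $\U$. The degrees of a homogeneous basis of the layer of $X$ are bounded by a constant $c$, which can be read on $\U$ and so does not depend on $d$. Choose $l\ge k$ such that every element of $\wh H_X$ vanishing in degrees $\le2l-c$ lies in the $k$th power of the maximal ideal. Choose $n\ge l$ which works for $\U\setminus\{X\}$ and the exponent $2l+1$.

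Let $b$ lie in the kernel. The radical of $B$ maps onto that of $B'$. So by induction and Lemma~\ref{cell}~(a),
\[
b=b_1+b_2,\qquad b_1\in\j^{2l+1},\qquad b_2=\sum_{a,a'}u_a\xi_{aa'}v_{a'} .
\]
Then $\phi(b_2)$ belongs to $\mathbb L\cap(\r\wh\E+\wh\E_{>2l})$. By Proposition~\ref{stable}, in degrees $\le2l$ the inclusion $\mathbb L\subset\wh\E$ is obtained from an inclusion of vector spaces by tensoring with $R$. Hence
\[
\phi(b_2)\in\r\,\mathbb L+\mathbb L_{>2l}\subset\big(\r\wh H_x+(\wh H_x)_{>2l-c}\big)\,\mathbb L .
\]
By Lemma~\ref{cell}~(b), every $\xi_{aa'}$ lies in the ideal between parentheses. But $H_X\to H_x/\r H_x$ is bijective in degrees $\le2l$. So the $\xi_{aa'}$ vanish in degrees $\le2l-c$. The maximal ideal of $\wh H_X$ maps into $\j$, hence $b_2\in\j^k$.
\cqfd

\begin{Cor}\label{PhiLoc}
The functor $\Phi$ is fully faithful on each $\G_d$. Every object of $\CC_\alpha$ comes from some $\G_d$ with $[d]=\alpha$. The module $\Phi(C_\sigma)$ is the trivial module.
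\end{Cor}

\proof
The first claim follows from Proposition~\ref{onto}. An object of $\CC_\alpha$ is a $B/\j^k$-module for some $\U$ and some $k$. By Propositions~\ref{onto} and~\ref{kernel}, it is a module over $\E/(\r\E+\E_{>2n})$ for suitable $n$ and $d$. The last claim follows from (R2), since $\underline P_\sigma=0$.
\cqfd

\section{Tensor products}\label{s5}

\subsection{Two actions}

Fix nonzero $d',d''$, and put $d=d'+d''$. We use the notation of Lemma~\ref{faithful} for
\[
\Y=\X_{d'}\times\X_{d''},\qquad\F=\L_{d'}\boxtimes\L_{d''}.
\]
In this section all graded spaces are completed, and we omit the hats. Put
\[
S=H^*(B(G_{d'}\times G_{d''})),\qquad\B=\Ext(\F,\F)\subset\End_S(\nabla).
\]
Let $e_n\in\B$ be the projector onto the sum of the $\L_{V'}\boxtimes\L_{V''}$ with $\dim V'+\dim V''=n$.

We identify $\Res\L_d$ with $\F$ by (\ref{ResL}), using the canonical identification for $V=0$. There are then two homomorphisms $U\to\B^{\rm op}$:
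\[
\gamma=\Res\circ\,\phi,\qquad\delta=(\phi\otimes\phi)\circ\Delta .
\]
We want to show that they are conjugate.

They make $\nabla^\vee=\Hom_S(\nabla,S)$ a $U$-module in two ways. For $\delta$, we get the tensor product of the equivariant homology groups of the two central fibres. For $\gamma$, we get by base change the equivariant Borel--Moore homology of
\[
\big\{z\in\QV_d\ \big|\ \lim_{t\to0}\lambda(t)\pi(z)=0\big\}.
\]
This is the graded version of Nakajima's tensor product variety. His theorem \cite[Theorem 6.12]{N2} states that the equivariant $K$-group of the tensor product variety is the tensor product of the universal standard modules, with matching highest weight vectors. The isomorphism is unique, by generic irreducibility, so it descends from a maximal torus to the Levi subgroup. We localize and apply the Riemann--Roch map, as in \cite[\S4.2]{F2}. After transposing, we obtain $J\in GL_S(\nabla)$ such that
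\begin{equation}\label{J}
\gamma(u)=J\delta(u)J^{-1}\quad(u\in U),\qquad Je_0=e_0 ,
\end{equation}
as operators on $\nabla$.

Both $\gamma$ and $\delta$ send the same polynomial in the Cartan generators to $e_n$. So $J$ commutes with every $e_n$. We must prove that $J$ comes from a morphism of sheaves, that is, $J\in\B$.

Let $\vartheta=\prod(c'-c'')\in S$, where $c'$ and $c''$ run over the Chern roots of $W^{d'}$ and $W^{d''}$.

\begin{Lem}\label{loc}
\begin{itemize}
\item[(a)] $\B[\vartheta^{-1}]=S[\vartheta^{-1}]\,\gamma(U)$.
\item[(b)] $\B=\B[\vartheta^{-1}]\cap\End_S(\nabla)$.
\item[(c)] $J\B J^{-1}=\B$.
\end{itemize}
\end{Lem}

\proof
Work equivariantly for $G_{d'}\times G_{d''}$. This tensors the $\Ext$-groups on $\X_d$ with $S$. The class $\vartheta$ acts nilpotently on complexes over the complement of the fixed locus of $\lambda$. So, after inverting $\vartheta$, restriction to the fixed locus is fully faithful and is isomorphic to $\Res$. Now (a) follows from Proposition~\ref{onto}.

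The cocharacter $\lambda$ acts trivially on $\QV_{d'}\times\QV_{d''}$. Before completion, the inclusion $\B\subset\End_S(\nabla)$ is therefore obtained from its analogue for $(G_{d'}\times G_{d''})/\lambda(\C^*)$ by adjoining a polynomial variable. Up to a scalar, $\vartheta$ is monic in this variable. So it acts injectively on $\End_S(\nabla)/\B$, and this persists after completion. This proves (b).

By (\ref{J}) we have $\gamma(U)\subset J\B J^{-1}$. By (a) and (b), $\B\subset J\B J^{-1}$. The increasing sequence of submodules $J^k\B J^{-k}$ of the noetherian $S$-module $\End_S(\nabla)$ is stationary. This gives (c).
\cqfd

\subsection{The intertwiner is geometric}

\begin{Prop}\label{inner}
The operator $J$ belongs to $\B$.
\end{Prop}

\proof
For $z=(x',x'')\in\Y$, let $\nu(z)=\dim V'+\dim V''$, where $V'$ and $V''$ label the strata $x'$ and $x''$. By (G1), the set $\Y_n=\{\nu\ge n\}$ is open, and its points with $\nu=n$ are closed in it. For $\V$ open, write $\B_\V=\Ext_\V(\F,\F)$.

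\smallskip
(i)\quad By (G1) and Lemma~\ref{layers}, the kernel of $\B\to\B_{\Y_n}$ is generated by the $e_k$ with $k<n$, and
\[
e_n\B_{\Y_n}e_n=\prod_{\nu(z)=n}H_z .
\]
By Lemma~\ref{loc}~(c), conjugation by $J$ induces an automorphism of this $S$-algebra. We claim that it is the identity.

Before completion, a point of $\Spec S$ is a pair of finitely supported functions from $\C$ to the dimension vectors, with sums $d'$ and $d''$. A general point of $\Spec H_z$ maps to a pair of functions whose nonzero values are the dimension vectors of the indecomposable summands of $x'$ and $x''$. These vectors determine the summands (\S\ref{charts}). So the finite maps $\Spec H_z\to\Spec S$ are birational onto distinct subvarieties. This remains true after completion, and the claim follows.

\smallskip
(ii)\quad Refine the chain $(\Y_n)$ to a chain of open sets, two consecutive members of which differ by one point. Let $\V'\subset\V$ be consecutive, with $\V\setminus\V'=\{z\}$.

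By (i), $J$ normalizes the kernel of $\B\to\B_\V$. By Lemma~\ref{layers}, the product of this ideal with $\nabla$ is the kernel of $\nabla\to\nabla_\V$. So $J$ acts on $\nabla_\V$ and normalizes $\B_\V$. Let $e\in\B_\V$ be the projector onto the summand of $e_{\nu(z)}\F$ supported on $z$, which is the constant sheaf. By (i) again, $J$ commutes with $e\B_\V e=H_z$.

We have $e\nabla_\V=H_z$, and $e\B_\V$ is the $H_z$-dual of $T_z$. Hence
\[
T_z=\Hom_{H_z}(e\B_\V,\,e\nabla_\V),\qquad r(v)(b)=bv .
\]
The formula $(J_Tt)(b)=J\,t(J^{-1}bJ)$ defines an $H_z$-linear operator $J_T$ on $T_z$, and $J_T\,r=rJ$.

\smallskip
(iii)\quad We show by induction along the chain that $J$ acts on $\nabla_\V$ as an element of $\B_\V$. Assume this for $\V'$, and lift the corresponding element to $a\in\B_\V$. Then $J-a$ maps $\nabla_\V$ into $D_z$.

The $H_z$-linear operator $J_T-a$ on $T_z$ therefore maps the image of $r$ into $r(D_z)$. By Lemma~\ref{faithful}~(a), it maps all of $T_z$ into $r(D_z)$. By Lemma~\ref{faithful}~(b), it equals $rb$ for a unique
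\[
b\in\Hom_{H_z}(T_z,D_z)\subset\B_\V .
\]
For $v\in\nabla_\V$, the elements $(J-a)v$ and $bv$ of $D_z$ have the same image under $r$. So they are equal, and $J=a+b$.
\cqfd

\begin{Thm}\label{tensor}
The functor $\Phi$ is a tensor functor.
\end{Thm}

\proof
The proof of Proposition~\ref{inner} applies to $J^{-1}$ as well, so $J$ is a unit of $\B$. Correcting (\ref{ResL}) by $J$, we get an isomorphism
\[
\theta_{d',d''}\colon\Res\L_d\to\L_{d'}\boxtimes\L_{d''}
\]
in the completed category. It commutes with $U$, and it is the canonical isomorphism on the summand $V=0$. Modules vanish in large degrees, so we may apply $M\boxtimes N$ to it. This gives natural isomorphisms of $U$-modules
\[
\Phi(M)\otimes\Phi(N)\cong\Phi(M\otimes N).
\]
If $d'$ or $d''$ is zero, we take the identity.

It remains to check associativity. The two resulting isomorphisms from $\Res_3\L_d$ to a triple external product differ by an automorphism $J'$ of $\Res_3\L_d$. It commutes with $U$, and $J'e_0=e_0$. Let $\B$ now denote the endomorphism algebra of $\Res_3\L_d$. It is torsion free by Lemma~\ref{faithful}~(c). The proof of Lemma~\ref{loc}~(a), applied twice, shows that $J'$ is central in $\B$.

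Therefore $e_0\B(J'-1)=0$. Now $e_0\F$ is the constant sheaf at the point $0$, so $e_0\B$ is the dual of $T_0=\nabla$. Hence $J'$ acts trivially on $\nabla$, and $J'=1$ by Lemma~\ref{faithful}~(c).
\cqfd

A coproduct on convolution algebras was constructed by Nakajima \cite{N5} for Yangians, by splitting the analogue of (\ref{ResL}) geometrically. Above, the splitting is dictated by the coproduct of $U$.

\section{An equivalence of tensor categories}\label{s6}

\subsection{Proof of Theorem~\ref{main}}

Let $(\A,\Xi)$ be either $(\H,\Psi)$ or $(\CC_\Z,\Phi)$. By Proposition~\ref{Psi}, Theorem~\ref{tensor} and Corollaries~\ref{PsiLoc} and~\ref{PhiLoc}, the functor $\Xi\colon\G\to\A$ is a tensor functor with three properties:
\begin{itemize}
\item[(i)] it maps $\G_d$ fully faithfully into $\A_{[d]}$;
\item[(ii)] every object of $\A_\alpha$ comes from some $\G_d$ with $[d]=\alpha$;
\item[(iii)] it sends every $C_\sigma$ to the unit object.
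\end{itemize}
We show that these properties determine $\A$. We regard a graded category as the disjoint union of its homogeneous parts.

Let $\widetilde\A$ be the $\Lambda$-graded tensor category whose part of degree $d$ is $\A_{[d]}$. By (i), $\G$ is a full tensor subcategory of $\widetilde\A$. By (iii), the $C_\sigma$ are invertible in $\widetilde\A$.

Choose a sequence $\sigma_1,\sigma_2,\dots$ in which every vertex occurs infinitely often. Let $\mathcal Q$ be the direct limit of
\[
\G\xrightarrow{\ C_{\sigma_1}\otimes-\ }\G\xrightarrow{\ C_{\sigma_2}\otimes-\ }\G\longrightarrow\cdots ,
\]
with the gradings shifted so that the arrows have degree $0$. This is a graded right $\G$-module category, defined in terms of $\G$ alone.

Send an object $M$ of the $n$th term to $(C_{\sigma_n}\otimes\cdots\otimes C_{\sigma_1})^{-1}\otimes M$. This defines a module functor $\mathcal Q\to\widetilde\A$, which is fully faithful by (i). It is essentially surjective by (ii) and (iii), because two vectors with the same class in $K_0(\D)$ differ by a combination of the $\underline\dim\,P_\sigma$.

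Let $\mathcal E$ be the tensor category of homogeneous linear module endofunctors of $\mathcal Q$. Left multiplication on $\widetilde\A\simeq\mathcal Q$ gives a tensor functor $\widetilde\A\to\mathcal E$. A module functor from $\G$ is determined by its value on the unit. So a module functor from $\mathcal Q$ to $\widetilde\A$ is the same as a sequence of objects $Z_n$, with isomorphisms
\[
Z_{n+1}\otimes C_{\sigma_{n+1}}\cong Z_n\qquad(n\ge0).
\]
Since the $C_\sigma$ are invertible, this is the same as the single object $Z_0$. Hence $\widetilde\A\to\mathcal E$ is an equivalence.

We obtain graded tensor equivalences
\[
\widetilde\H\simeq\mathcal E\simeq\widetilde\CC_\Z ,
\]
whose composite is isomorphic to the identity on $\G$. The sublattice $\Lambda_0$ maps isomorphically onto $K_0(\D)$. Keeping only the degrees in $\Lambda_0$, and taking direct sums, we get a tensor equivalence $\H\simeq\CC_\Z$.

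Any homogeneous object of $\G$ can be moved to a degree in $\Lambda_0$ by multiplying it by objects $C_\sigma^{\pm1}$. So, by (iii), the equivalence sends $\Psi(M)$ to $\Phi(M)$. Taking $M=L_x$ and $M=M_x$ and using (R2), we get the last assertion of the theorem.
\cqfd

\subsection{Proof of Corollary~\ref{cor}}

The equivalence matches the Serre subcategories generated by corresponding simple objects, which gives (a). The definition of $\H$ does not involve $q$. Replacing functors by graded functors in this definition gives the graded version in (b), because $\Res$ and its associativity isomorphisms respect cohomological degrees. The functors $L_X$ and $M_X$ are graded. Finally $\CC_\Z$ is rigid, which gives (c).
\cqfd

\begin{remark}\label{hall}
{\rm
Let $X$ and $Y$ be the first and the last term of an exact triangle. By base change and (H), the product of $M_X$ and $M_Y$ is the functor
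\[
F\longmapsto H_c^*\big(\Ext^1(Y,X),F\big)^* ,
\]
up to a shift. Here $F$ is pulled back along the map which sends a class to its middle term. Over a finite field, replace $F$ by a function and $H_c^*$ by a sum. The result is the derived Hall product of \cite{T}, up to the usual rescaling of the basis.

On the other hand, the structure constants of the graded version of $\H$ in the basis $(L_X)$ are the graded multiplicities of $IC_X\boxtimes IC_Y$ in $\Res IC_Z$. By Proposition~\ref{Psi}, they can be computed on graded quiver varieties. There they define the quantum Grothendieck ring of \cite{VV}, up to normalizing powers of $t$. So the two rings compared in \cite{HL} are two descriptions of the product (\ref{product}).
}
\end{remark}

\begin{example}\label{ex}
{\rm
Take $\g=\mathfrak{sl}_2$. Then $\M$ is the stack of perfect complexes of vector spaces. Let $\U$ consist of $0$ and $X=\C\oplus\C[1]$. The corresponding simple modules are the trivial module and a three-dimensional one. A chart is $[\mathbb A^1/(\C^*)^2]$, where the torus acts with weight $a-b$.

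Put $S=\C[a,b]$. By Lemma~\ref{layers}, the extension algebras on the chart and on $\U$ are respectively
\[
\begin{pmatrix}S&(a-b)S\\ S&S\end{pmatrix}
\qquad\mbox{and}\qquad
\begin{pmatrix}\C+(a-b)S&(a-b)S\\ S&S\end{pmatrix}.
\]
Over the first algebra, the simple module of the open point has a self-extension. It comes from the automorphisms of the acyclic complex $\C\to\C$. Over the second algebra it has none, as is the case for the trivial $U$-module. By Theorem~\ref{main}, the second algebra describes all finite-dimensional $U$-modules with these two composition factors.
}
\end{example}

\begin{thebibliography}{KKK}\small
\bibitem[BN]{BN} J. Beck, H. Nakajima, {\em Crystal bases and two-sided cells of quantum affine algebras}, Duke Math. J. 123 (2004).
\bibitem[CP]{CP} V. Chari, A. Pressley, {\em Weyl modules for classical and quantum affine algebras}, Represent. Theory 5 (2001).
\bibitem[F1]{F1} R. Fujita, {\em Affine highest weight categories and quantum affine Schur--Weyl duality of Dynkin quiver types}, Represent. Theory 26 (2022).
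\bibitem[F2]{F2} R. Fujita, {\em Geometric realization of Dynkin quiver type quantum affine Schur--Weyl duality}, arXiv:1803.01538.
\bibitem[F3]{F3} R. Fujita, {\em Graded quiver varieties and singularities of normalized R-matrices for fundamental modules}, Selecta Math. 28 (2022).
\bibitem[GTL]{GTL} S. Gautam, V. Toledano Laredo, {\em Yangians, quantum loop algebras, and abelian difference equations}, J. Amer. Math. Soc. 29 (2016).
\bibitem[GV]{GV} V. Ginzburg, E. Vasserot, {\em Langlands reciprocity for affine quantum groups of type $A_n$}, Int. Math. Res. Not. (1993).
\bibitem[Go]{Go} M. Gorsky, {\em Semi-derived and derived Hall algebras for stable categories}, Int. Math. Res. Not. (2018).
\bibitem[Ha]{Ha} D. Happel, {\em Triangulated categories in the representation theory of finite-dimensional algebras}, Cambridge, 1988.
\bibitem[HL]{HL} D. Hernandez, B. Leclerc, {\em Quantum Grothendieck rings and derived Hall algebras}, J. reine angew. Math. 701 (2015).
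\bibitem[JMW]{JMW} D. Juteau, C. Mautner, G. Williamson, {\em Parity sheaves}, J. Amer. Math. Soc. 27 (2014).
\bibitem[KKK]{KKK} S.-J. Kang, M. Kashiwara, M. Kim, {\em Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras}, Invent. Math. 211 (2018).
\bibitem[Ka]{Ka} S. Kato, {\em An algebraic study of extension algebras}, Amer. J. Math. 139 (2017).
\bibitem[KS]{KS} B. Keller, S. Scherotzke, {\em Graded quiver varieties and derived categories}, J. reine angew. Math. 713 (2016).
\bibitem[Kh]{Kh} A. Khan, {\em Lisse extensions of weaves}, arXiv:2501.04114.
\bibitem[LP]{LP} B. Leclerc, P.-G. Plamondon, {\em Nakajima varieties and repetitive algebras}, Publ. RIMS 49 (2013).
\bibitem[LZ]{LZ} Y. Liu, W. Zheng, {\em Enhanced six operations and base change theorem for higher Artin stacks}, arXiv:1211.5948.
\bibitem[MN]{MN} K. McGerty, T. Nevins, {\em Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018).
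\bibitem[N1]{N1} H. Nakajima, {\em Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. 14 (2001).
\bibitem[N2]{N2} H. Nakajima, {\em Quiver varieties and tensor products}, Invent. Math. 146 (2001).
\bibitem[N3]{N3} H. Nakajima, {\em Quiver varieties and $t$-analogs of $q$-characters of quantum affine algebras}, Ann. of Math. 160 (2004).
\bibitem[N4]{N4} H. Nakajima, {\em Extremal weight modules of quantum affine algebras}, Adv. Stud. Pure Math. 40 (2004).
\bibitem[N5]{N5} H. Nakajima, {\em Quiver varieties and tensor products, II}, arXiv:1207.0529.
\bibitem[N6]{N6} H. Nakajima, {\em Affine cellularity of quantum affine algebras}, J. Algebra 441 (2015).
\bibitem[SS]{SS} S. Scherotzke, N. Sibilla, {\em Quiver varieties and Hall algebras}, Proc. London Math. Soc. 112 (2016).
\bibitem[T]{T} B. To\"en, {\em Derived Hall algebras}, Duke Math. J. 135 (2006).
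\bibitem[TV]{TV} B. To\"en, M. Vaqui\'e, {\em Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup. 40 (2007).
\bibitem[VV]{VV} M. Varagnolo, E. Vasserot, {\em Perverse sheaves and quantum Grothendieck rings}, Progr. Math. 210 (2003).
\bibitem[Y]{Y} S. Yanagida, {\em Geometric derived Hall algebra}, arXiv:1912.05442.
\end{thebibliography}
\end{document}
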